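# Polynomial estimates in Shirshov's height theorem

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

### 1.1. Summary

By Shirshov's theorem, a word over $l$ letters that is not $n$-divisible is a product of a bounded number of powers of words shorter than $n$. The best previous bound on this number, the *height*, is the bound $l\,n^{O(\log n)}$ of Belov and Kharitonov. We prove the polynomial bound $O(l\,n^{24})$ (Theorem 1 and §§2–4).

We also raise the lower bound from order $ln^2$ to $l\,n^{4-o(1)}$, so the height of these words is not quadratic in $n$ (Theorem 2 and §5). For the number of periodic fragments with short periods, we show that the exponent $4$ is exact (Theorem 3). The exact exponent of the height itself is not determined here.

### 1.2. Shirshov's height theorem

Fix an ordered alphabet of $l$ letters and an integer $n\ge2$. Write $u\succ v$ if the words $u,v$ differ at some common position and $u$ has the larger letter at the first such position. Two words are thus *comparable* unless one is a beginning of the other. Subwords are contiguous, and a *tail* is a suffix.

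**Definition 1.1.** A word $W$ is *$n$-divisible* if $W=vu_1\cdots u_n$ with $u_1\succ\dots\succ u_n$.

It suffices that $W$ contain $n$ disjoint subwords decreasing from left to right, because extending words to the right preserves $\succ$.

**Definition 1.2.** The following suprema are taken over the words $W$ that are not $n$-divisible.

- $H(n,l)$ is the supremum of the *height* of $W$, the least $h$ such that $W=v_1^{k_1}\cdots v_h^{k_h}$ with all $|v_i|<n$.
- $\Psi(n,d,l)$ is the supremum of $|W|$ when $W$ contains no $d$-th power of a nonempty word.
- $P(k,n,l)$ is the supremum of the number of disjoint subwords $z_1^2,z_2^2,\dots$ of $W$, where the $z_i$ are distinct nonempty words of length at most $k$.

Shirshov [11] proved that $H(n,l)$ is finite. Suppose an algebra satisfies an *admissible* multilinear identity of degree $n$, that is, one with a coefficient equal to $1$. Then every word in its generators is a linear combination of words of the same length that are not $n$-divisible. Hence $H(n,l)$ also bounds the height of such an algebra with $l$ generators.

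### 1.3. $n$-divisibility and Dilworth's theorem

The *width* of a sequence of distinct elements of a linearly ordered set is the greatest length of a decreasing subsequence.

**Dilworth's theorem** [3], in the case we need. *A finite sequence of width $w$ can be partitioned into $w$ increasing subsequences.*

Latyshev [9] applied this theorem to multilinear words. Belov and Kharitonov [2], following a suggestion of Chelnokov, extended the method to arbitrary words.

### 1.4. Estimates of the height and the nilpotency degree

Kolotov [8] bounded the height by $l^{l^n}$, and Belov [1] by $2nl^{n+1}$. Belov and Kharitonov [2] reached $l\,n^{(12+o(1))\log_3n}$. Kharitonov's thesis [7] gives their estimate in the form
$$H(n,l)\le 2^{96}\,l\,n^{12\log_3n+36\log_3\log_3n+91},$$
together with a similar estimate for $\Psi$, and leaves open whether a polynomial bound exists. The lower bound recorded there, $(l-1)n^2/4+1$, comes from generic matrices. The thesis also bounds the number of cyclically distinct periodic fragments of period $2$ or $3$ by $O(ln^2)$.

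For algebras with the identity $x^n=0$ over an infinite field, Domokos [4] bounded the nilpotency index by $(l+2)n^4$, using invariant theory and a theorem of Derksen and Makam. That result does not bound $H$ or $\Psi$.

### 1.5. Main results

Throughout, $C$ denotes absolute constants and $C_\varepsilon$ denotes constants depending only on $\varepsilon$.

**Theorem 1.** *For all $n\ge2$ and $l\ge1$,*
$$H(n,l)\le C\,l\,n^{24}.$$

In a word without $d$-th powers, each factor $v_i^{k_i}$ is shorter than $nd$. The full linearization of $x^n=0$ is admissible. Theorem 1 therefore gives the following.

**Corollary.** *We have $\Psi(n,d,l)\le Cld\,n^{25}$. An $l$-generated algebra over any commutative ring, with an admissible multilinear identity of degree $n$, has height at most $Cl\,n^{24}$ over the words shorter than $n$. An $l$-generated ring with the identity $x^n=0$ has nilpotency index at most $Cl\,n^{25}$.*

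**Theorem 2.** *Let $\varepsilon>0$. For $n\ge n_0(\varepsilon)$, $l\ge2$ and $d\ge n$,*
$$H(n,l)\ge l\,n^{4-\varepsilon},\qquad \Psi(n,d,l)\ge ld\,n^{4-\varepsilon}.$$

**Theorem 3.** *For every $\varepsilon>0$,*
$$P(k,n,l)\le C_\varepsilon\, l\,k^{C_\varepsilon}n^{4+\varepsilon}.$$
*Conversely, $P(k,n,l)\ge l\,n^{4-\varepsilon}$ for $n\ge n_0(\varepsilon)$, $l\ge2$ and $k\ge C_\varepsilon\log n$. In particular, if $k=n^{o(1)}$ and $k/\log n\to\infty$, then $P(k,n,l)=l\,n^{4+o(1)}$ uniformly in $l\ge2$.*

### 1.6. Methods

From [2, 7] we take the colouring by Dilworth chains and the view of positions as moments of time. We also use their observation that a subword with $n$ pairwise comparable tails cannot have $n$ disjoint occurrences.

The new tool is a chain partition of least cost, where the price of a link grows sublinearly with its span in time. We study it through Fulkerson's correspondence between chain partitions and matchings [6] and Egerváry's duality theorem. The lower bound uses move-to-front lists. Its numerical recursion, with threshold $4$, is the one familiar from doubling strategies in online search.

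## 2. Estimates for the number of chains

### 2.1. Plan of the proof

We shall rotate a list of distinct words one letter at a time and follow the least cost of partitioning the list into increasing chains. The prices are arranged so that a full turn lowers the price of every link by a fixed factor. A single step can lower the cost only by the cost of cutting the chains wherever the first letter changes.

We therefore need to show that an optimal partition has few chains. Lemmas 2.3 and 2.4 give two such estimates. The rotation is carried out in §3.

### 2.2. Application of Egerváry's theorem

Fix $N=2^m$ and put
$$\sigma=1.005,\qquad r\in\{1.345,\ \sqrt2\},\qquad F=r^{m+1}.$$
A *window of rank $h$* is a dyadic interval of $2^h$ integers in $\{0,\dots,N-1\}$. Let $\delta(s,t)$ be the least rank of a window containing both $s$ and $t$.

**Definition 2.1.** A *configuration* consists of:

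- a set $Q\subseteq\{0,\dots,N-1\}$ of *points*;
- distinct values $v_t$, $t\in Q$, in a linearly ordered set;
- for each *rising pair* $s<t$, $v_s<v_t$, a *price* $c(s,t)$ with $r^{\delta(s,t)}\le c(s,t)\le\sigma r^{\delta(s,t)}$.

A *chain* is an increasing subsequence, and its *links* are its pairs of consecutive points. Its *cost* is $F$ plus the prices of its links.

Let $E(Q)$ be the least total cost of a partition of $Q$ into chains. Fix an optimal partition and let $M(Q)$ be its number of chains. Let $w(Q)$ be the width of $(v_t)$. In the rest of §2, chains and links are those of the fixed partition.

**Lemma 2.1.** *There are real numbers $a_t,b_t$, $t\in Q$, such that:*

1. *$b_s-a_t\le c(s,t)$ for every rising pair, with equality for links;*
2. *$a_t=0$ at the first point of each chain, and $b_t=F$ at the last.*

*Proof.* Take two copies of $Q$. For each rising pair, join the left copy of $s$ to the right copy of $t$ by an edge of weight $F-c(s,t)>0$. Chain partitions correspond to matchings, and the cost of a partition is $F|Q|$ minus the weight of its matching.

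Egerváry's theorem [10, Theorem 17.1] states that the maximum weight of a bipartite matching equals the least sum of nonnegative vertex numbers such that the numbers at the ends of each edge add up to at least its weight. For an optimal matching and optimal numbers, equality therefore holds on matched edges, and unmatched vertices receive $0$. Let $F-b_s$ be the number at the left copy of $s$, and $a_t$ the number at the right copy of $t$. ∎

**Definition 2.2.** Let $J=[\alpha,\beta]$, with $\alpha<\beta$, and let $I$ be a window.

- A point $t$ *meets* $J$ if $a_t\le\beta$ and $b_t\ge\alpha$. The width of the set of points of $I$ that meet $J$ is denoted by $w(I,J)$.
- A *crossing* of $J$ is a nonempty run of consecutive points of a chain whose first point $s$ has $a_s\le\alpha$ and whose last point $t$ has $b_t\ge\beta$.
- A chain *crosses $(I,J)$* if it has a crossing of $J$ contained in $I$.

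The number $w(I,J)$ is monotone in $I$ and $J$. A crossing of $J$ is a crossing of each subinterval of $J$. Every chain is a crossing of $[0,F]$.

**Lemma 2.2.** *Consider a crossing of $J=[\alpha,\beta]$ that is minimal under inclusion. Each of its links $(s,t)$ satisfies $\alpha<a_t<b_s<\beta$, and its first point meets $J$. If $|J|\le r^{h+1}$, it lies in one window of rank $h$.*

*Proof.* If $a_t\le\alpha$ or $b_s\ge\beta$, the crossing could be shortened. Also $b_s-a_t=c(s,t)>0$. This proves the inequalities. The first point thus has $a\le\alpha<b$, so it meets $J$. Finally, every link has $r^{\delta(s,t)}\le c(s,t)<|J|$, which gives $\delta(s,t)\le h$. ∎

### 2.3. The basic lemma for arbitrary periods

**Lemma 2.3 (Basic).** *For $r=1.345$, every configuration satisfies*
$$M(Q)F\le100\,N^{0.499}\,w(Q)^{10}.$$

*Proof.* Put $K=1.05$. Direct calculation gives
$$(r-\sigma)r^6>2,\qquad K^6+\tfrac1{16}<K^7,\qquad rK<2^{0.499}. \tag{1}$$
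Let $I$ have rank $h$, and let $J=[\alpha,\beta]$ have length $r^{h+1}$. We prove by induction on $h$ that the number $X$ of chains crossing $(I,J)$ satisfies
$$X\le64K^h\,w(I,J)^{10}. \tag{2}$$
Write $w=w(I,J)$. If $h\le6$, then $X\le|I|\le64$, and $X=0$ when $w=0$ by Lemma 2.2.

Let $h\ge7$, and let $I_1,I_2$ be the left and right halves of $I$. For each of the $X$ chains choose a minimal crossing of $J$ inside $I$. Suppose that $X_1$ of these lie in $I_1$, that $X_2$ lie in $I_2$, and that $X_0$ use both halves.

A crossing of the last kind has a link $(s,t)$ from $I_1$ to $I_2$, and $b_s-a_t\ge r^h$. By Lemma 2.2, $b_s>\alpha+r^h$ and $a_t<\beta-r^h$. Its chain therefore crosses both $(I_1,[\alpha,\alpha+r^h])$ and $(I_2,[\beta-r^h,\beta])$. The induction hypothesis gives
$$X_0+X_1\le64K^{h-1}w^{10},\qquad X_0+X_2\le64K^{h-1}w^{10}. \tag{3}$$

Now put $J_1=[\beta-r^{h-6},\beta]$ and $J_2=[\alpha,\alpha+r^{h-6}]$. If $s\in I_1$ meets $J_1$ and $t\in I_2$ meets $J_2$, then (1) gives
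$$b_s-a_t\ge r^{h+1}-2r^{h-6}>\sigma r^h.$$
By Lemma 2.1 this pair is not rising, so $v_s>v_t$. Hence $w(I_1,J_1)+w(I_2,J_2)\le w$.

Choose $i\in\{1,2\}$ with $w(I_i,J_i)\le w/2$. By Lemma 2.2, each of the $X_i$ chains crosses $J_i$ within one of the $2^6$ windows of rank $h-7$ in $I_i$. By induction,
$$X_i\le2^6\cdot64K^{h-7}(w/2)^{10}.$$
Together with (3) this yields $X\le64K^{h-7}(K^6+\frac1{16})w^{10}$, and (2) follows from (1).

Taking $h=m$ and $J=[0,F]$, we obtain $M(Q)F\le64r(rK)^mw(Q)^{10}$, as required. ∎

### 2.4. The basic lemma for short periods

The next estimate is needed only for Theorem 3.

**Lemma 2.4 (Basic).** *Let $r=\sqrt2$ and $\varepsilon>0$. There are integers $R=2^p$ and $q$, depending only on $\varepsilon$, with the following property. If $N$ is a power of $R^2$ and $0<\eta<1$, then every configuration satisfies*
$$M(Q)F\le\eta E(Q)+2(3/\eta)^qN^{1/2+\varepsilon}w(Q)^2.$$

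*Proof.* Choose $p\ge1$ so that $K=512p^3$ is at most $R^{2\varepsilon}$, and put $q=2pR$. Write $N=R^{2g}$ and $\lambda_i=R^i/2$.

A *box of tier $i$* is a pair $(I,J)$, where $I$ has rank $2pi$ and $J=[x\lambda_i,(x+1)\lambda_i]$ with $x\in\mathbb Z$. For $i\ge1$, the window $I$ has $R^2$ *subwindows* $I'$ of rank $2p(i-1)$, and $J$ has $R$ *cells* $J'$ of length $\lambda_{i-1}$. These give $R^3$ boxes of tier $i-1$.

**Step 1: descendants of a box.** Let a chain $\Gamma$ cross a box $(I,J)$ of tier $i\ge1$, and fix a minimal crossing of $J$ by $\Gamma$ inside $I$.

If this crossing lies in one subwindow $I'$, call $\Gamma$ *straight* in the box. The *children* of the box for $\Gamma$ are then the $R$ boxes $(I',J')$.

Otherwise call $\Gamma$ *bent*. The crossing then has a link $(s,t)$ between different subwindows. The interval $[a_t,b_s]\subset J$ has length $c(s,t)>2\lambda_{i-1}$, so it contains a cell $J^*$. Both the part of the crossing ending at $s$ and the part beginning at $t$ cross $J^*$. By Lemma 2.2, $\Gamma$ crosses $J^*$ within two different subwindows, and every other cell within at least one. Choose $R+1$ such boxes as the children: two for $J^*$ and one for each other cell.

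For a box crossed by $\Gamma$, put $\mu_\Gamma=1$ if its tier is $0$. Otherwise let $\mu_\Gamma$ be $1/R$ times the sum of the values of $\mu_\Gamma$ on its children. We claim that every box of tier $i$ satisfies
$$\sum_{\Gamma\text{ crossing }(I,J)}\mu_\Gamma(I,J)^{-q}\le K^iw(I,J)^2. \tag{4}$$
This is clear for $i=0$. Let $i\ge1$ and write $w=w(I,J)$.

**Step 2: bent chains.** For a bent chain let $\mu_{J'}$ be the value on the child with cell $J'$, taking the smaller value when $J'=J^*$. Two uses of the inequality of arithmetic and geometric means give
$$\mu_\Gamma(I,J)\ge2^{1/R}\prod_{J'}\mu_{J'}^{1/R},\qquad \mu_\Gamma(I,J)^{-q}\le R^{-3}\sum_{J'}\mu_{J'}^{-q}.$$
There are $R^3$ smaller boxes. By induction, the bent chains contribute at most $K^{i-1}w^2$ to (4).

**Step 3: straight chains.** Put $\bar w(I')=R^{-1}\sum_{J'}w(I',J')$. By the inequality of means, Hölder's inequality and induction, the chains that are straight with subwindow $I'$ contribute at most
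$$\sum_\Gamma\prod_{J'}\mu_\Gamma(I',J')^{-q/R}\le\prod_{J'}\bigl(K^{i-1}w(I',J')^2\bigr)^{1/R}\le K^{i-1}\bar w(I')^2.$$

To estimate $\sum\bar w(I')^2$, colour the points of $I$ meeting $J$ with $w$ colours, so that each colour is increasing. Then $w(I',J')$ is at most the number of colours that have a point in $I'$ meeting $J'$.

Fix one colour and a set of $\rho$ subwindows. List from left to right those of them in which the colour meets some cell. Number the cells from $1$ to $R$ upwards, and let $x_u$ and $y_u$ be the lowest and highest cells met in the $u$-th listed subwindow. Let the least window containing the $u$-th and $(u+1)$-st subwindows have rank $2p(i-1)+d_u$, where $1\le d_u\le2p$. Lemma 2.1 gives
$$(y_u-x_{u+1}-1)\lambda_{i-1}\le2R^{i-1}2^{d_u/2},\qquad\text{so}\qquad y_u-x_{u+1}+1\le6\cdot2^{d_u/2}.$$
Each window is the least common window of at most one consecutive pair. Hence a value $d$ occurs among the $d_u$ at most $\min(\rho,R^22^{-d})\le R\sqrt\rho\,2^{-d/2}$ times. It follows that
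$$\sum_u(y_u-x_u+1)\le R+\sum_u(y_u-x_{u+1}+1)\le13pR\sqrt\rho.$$

Summing over the colours, we see that any $\rho$ of the numbers $\bar w(I')$ have sum at most $13pw\sqrt\rho$. The $\rho$-th largest is therefore at most $13pw/\sqrt\rho$, and
$$\sum_{I'}\bar w(I')^2\le169p^2w^2(1+\ln R^2)\le507p^3w^2.$$
With Step 2 this proves (4).

**Step 4: the top box.** Every chain $\Gamma$ crosses the box of tier $g$ with $J=[0,\lambda_g]$. Let $\mu_\Gamma$ now denote its value on this box. Then $\lambda_g\mu_\Gamma$ is the total length of the intervals of the descendants of tier $0$.

Passing to children preserves total length, except that a box in which $\Gamma$ is bent adds $|J^*|$. Charge this to the link $(s,t)$ chosen in Step 1. The link determines the tier and the window of the box, and descendants of the same tier are distinct boxes. The cells charged to $(s,t)$ are thus non-overlapping parts of $[a_t,b_s]$, which has length $c(s,t)$. So $\lambda_g\mu_\Gamma$ is at most the cost of $\Gamma$, and
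$$\sum_\Gamma\mu_\Gamma\le E(Q)/\lambda_g\le3E(Q)/F.$$

If $M(Q)F>\eta E(Q)$, the mean of the $\mu_\Gamma$ is less than $3/\eta$. Convexity and (4) then give $M(Q)\le(3/\eta)^qK^gw(Q)^2$. Since $K^g\le N^\varepsilon$ and $F=\sqrt{2N}$, the lemma follows. ∎

## 3. Estimates of piecewise periodicity

For a word $z$, let $z^{(j)}$ be the result of moving the last letter to the front $j$ times.

**Proposition 3.1.** *Let $z_1,\dots,z_T$ be distinct words of length $k$ over $l$ letters. Suppose that for every $j$ the sequence $z_1^{(j)},\dots,z_T^{(j)}$ has width at most $w$. Then*

(a) $T\le Cl\,k^2w^{20}$;

(b) $T\le C_\varepsilon l\,k^{C_\varepsilon}w^{4+\varepsilon}$ *for every $\varepsilon>0$.*

We prove both parts together. We may assume $T\ge l$ and $\varepsilon<1/4$. Let $N\le T/l$ be the largest power of $2$ in case (a), and the largest power of $R^2$ in case (b). It suffices to bound $N$. Put
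$$\Delta=\lceil\log_2(2kw)\rceil,\qquad \eta=\frac1{1000k\Delta}.$$
With the appropriate $r$, the basic lemmas show that every configuration satisfies
$$M(Q)F\le\eta E(Q)+B\,w(Q)^\gamma. \tag{5}$$
Here $B=100N^{0.499}$ and $\gamma=10$ in case (a), while $B=2(3/\eta)^qN^{1/2+\varepsilon}$ and $\gamma=2$ in case (b).

### 3.1. Application of Dilworth's theorem

For each $j=1,\dots,k$, colour the sequence $(z_t^{(j)})$ with $w$ colours, each increasing. Within one colour the first letter changes at most $l-1$ times. There are thus fewer than $kwl$ changes in total.

Among $l$ disjoint segments of $N$ consecutive indices, one contains at most $kw$ changes. Keep only this segment and renumber it $0,\dots,N-1$. Let $\Lambda_j$ be the number of pairs (colour, first letter) occurring in it for the $j$-th shift. Then
$$\Lambda_1+\dots+\Lambda_k\le2kw. \tag{6}$$

### 3.2. The process on cyclic shifts

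For $0\le j\le k$, define a configuration $Q_j$ on all $N$ points, with values $z_t^{(j)}$. A rising pair has price $r^{\delta(s,t)}$ if its two words differ within their first $j$ letters, and price $\sigma r^{\delta(s,t)}$ otherwise. Put $E_j=E(Q_j)$.

**Lemma 3.2.** *For $1\le j\le k$,*
$$(1-\Delta\eta)E_{j-1}\le E_j+\Delta Bw^{\gamma-1}\Lambda_j.$$

*Proof.* For a letter $x$, let $Q_{j,x}$ be the part of $Q_j$ whose words begin with $x$. Put $S=\sum_xE(Q_{j,x})$. If $z^{(j)}=xu$, then $z^{(j-1)}=ux$. So $Q_j$ and $Q_{j-1}$ induce the same order and the same prices on the points of $Q_{j,x}$. Uniting optimal partitions of these parts gives $E_{j-1}\le S$.

Suppose a configuration $Q$ is split by a threshold on its values into $Q'$ and $Q''$. Each chain is cut at most once, so
$$E(Q')+E(Q'')\le E(Q)+M(Q)F.$$
At most $2kw$ first letters occur in $Q_j$. Repeatedly halving the ordered set of these letters therefore splits $Q_j$ into the parts $Q_{j,x}$ in at most $\Delta$ rounds.

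In each round the current parts $Q$ satisfy $\sum E(Q)\le S$, $\sum w(Q)\le\Lambda_j$ and $w(Q)\le w$. By (5), a round raises the total cost by at most $\eta S+Bw^{\gamma-1}\Lambda_j$. Hence $S\le E_j+\Delta(\eta S+Bw^{\gamma-1}\Lambda_j)$, and the lemma follows. ∎

### 3.3. Completion of the proof of Proposition 3.1

Iterating Lemma 3.2 and using (6), we get
$$(1-k\Delta\eta)E_0\le E_k+2k\Delta Bw^\gamma.$$
The configurations $Q_0$ and $Q_k$ have the same values. Since the words are distinct, each price in $Q_0$ is $\sigma$ times the corresponding price in $Q_k$. By (5),
$$E_k\le\sigma^{-1}E_0+M(Q_0)F\le(\sigma^{-1}+\eta)E_0+Bw^\gamma.$$
Now $1-\sigma^{-1}-2k\Delta\eta=\frac1{201}-\frac1{500}>\frac1{400}$. Also $E_0\ge N$, since each point either begins a chain or ends a link. Therefore
$$N\le1200\,k\Delta Bw^\gamma.$$

In case (a) this gives $N^{0.501}\le Ck\Delta w^{10}\le C(kw^{10})^{1.002}$, so $N\le Ck^2w^{20}$.

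In case (b) it gives $N^{1/2-\varepsilon}\le C_\varepsilon(k\Delta)^{q+1}w^2\le C_\varepsilon k^{q+2}w^{2+\varepsilon}$. Since $\varepsilon$ is arbitrary, (b) follows. ∎

A square $z^2$ contains every cyclic shift of $z$. So the roots of any one length in the definition of $P(k,n,l)$ satisfy the hypothesis of Proposition 3.1 with $w=n-1$. Summing (b) over the lengths proves **the upper bound in Theorem 3**.

## 4. The estimate of the height in the sense of Shirshov

### 4.1. Finding the non-periodic fragments

Let $W$ be a word that is not $n$-divisible. Words shorter than $4n$ have height at most $7$, so assume $|W|\ge4n$. Write $W=B_0B_1\cdots B_fV$, where $|B_i|=n$ and $|V|<n$. Call an index $1\le i\le f-2$ *regular* if $B_iB_{i+1}B_{i+2}$ has a period less than $n$. Let $U$ be the number of irregular indices.

**Lemma 4.1.** $U\le Cl\,n^{24}$.

*Proof.* For irregular $i$ put $u_i=B_{i-1}B_iB_{i+1}B_{i+2}$. The $n$ longest tails of $u_i$ are pairwise comparable. Indeed, if one were a beginning of another, the longer would have a period less than $n$, and $i$ would be regular.

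Consequently $u_i$ does not have $n$ disjoint occurrences in $W$. Otherwise we could take these tails in decreasing order, one from each occurrence, and $W$ would be $n$-divisible.

Keep the irregular indices in the most frequent residue class modulo $4$, so that the occurrences $u_i$ are disjoint. After repetitions are discarded, at least $U/(4n)$ words remain. Their sequence has width less than $n$, so it has an increasing subsequence $z_1\prec\dots\prec z_T$ with $T\ge U/(4n^2)$.

Fix $j$ and write $z_t=x_ty_t$ with $|y_t|=j$, so that $z_t^{(j)}=y_tx_t$. Suppose $s<t$ and $y_sx_s\succ y_tx_t$. Then $y_s\succ y_t$, because $y_s=y_t$ would imply $x_s\prec x_t$. The $y_t$ are disjoint subwords of $W$, so $(z_t^{(j)})$ has width less than $n$. Proposition 3.1(a), with $k=4n$, gives $T\le Cl\,n^{22}$. ∎

### 4.2. Completion of the proof of Theorem 1

We use a standard fact of Fine–Wilf type [5]. Suppose a subword of period $p$ is continued to the right by a subword of period $p'$ that overlaps it in at least $p+p'$ letters. Then their union has period $p$. Indeed, for each successive new position $x$ we have $W_x=W_{x-p'}=W_{x-p'-p}=W_{x-p}$.

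It follows that $B_i\cdots B_{i'}$ has a period less than $n$ whenever $i,\dots,i'$ are all regular. Such a word has height at most $2$, and so does a single block. There are at most $U+1$ maximal runs of regular indices, $U+3$ other blocks, and the remainder $V$. The height of $W$ is therefore at most $4U+9$. By Lemma 4.1, **Theorem 1 is proved**. ∎

## 5. Lower estimates

### 5.1. Plan of the construction

We run through all vectors with $D$ coordinates in lexicographic order. Each vector is written as a word by reading its coordinates, with repetitions, according to a fixed schedule. The schedule is chosen so that the tails from any given position are nondecreasing once about $D/4$ of the coordinates are fixed.

### 5.2. Schedules

**Definition 5.1.** Let $u$ be a word over $\{1,\dots,D\}$. Its *list* consists of its letters in order of first occurrence, followed by the missing letters in increasing order. Its *defect* is the least number of letters whose removal makes the list increasing.

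An *$m$-schedule of size $D$* is a word that contains all $D$ letters, has an increasing list, and all of whose tails have defect at most $m$.

Prefixing a letter to a word moves that letter to the front of the list.

**Lemma 5.1.** *For every $\varepsilon>0$ there are $m$ and an $m$-schedule of size $D>(4-\varepsilon)(m+1)$.*

*Proof.* Let $\lambda$ be the supremum of $D/(m+1)$ over all schedules, and suppose $\lambda<4$. Let $D(m)$ be the largest size of an $m$-schedule. Erasing the largest letter shows that all sizes from $0$ to $D(m)$ occur.

Replace each letter of an $m$-schedule by an increasing run of $t$ consecutive letters. The result is a $t(m+1)$-schedule of $t$ times the size, where the extra $t$ covers tails beginning inside a run. As $D(m)$ is nondecreasing, it follows that
$$D(m)/m\to\lambda. \tag{7}$$

Choose a rational $\theta$ with $\max(1,\lambda)<\theta<4$. We construct an unbounded rational sequence $0=y_0<y_1<\cdots$ whose increments $c_i=y_i-y_{i-1}$ take finitely many values and satisfy
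$$y_{i+1}\ge\theta c_i\qquad(i\ge1). \tag{8}$$
Start with $y_1=1$, and put $y_{i+1}=\theta c_i$ as long as this exceeds $y_i$. Meanwhile the ratios $\rho_i=y_i/y_{i-1}>1$, $i\ge2$, satisfy
$$\rho_{i+1}=\theta-\theta/\rho_i\le\rho_i-(2\sqrt\theta-\theta).$$
Since $2\sqrt\theta>\theta$, we eventually reach $\theta c_i\le y_i$. From then on keep the increments constant. This gives (8).

Rescale the sequence by a rational factor so that all $c_i\le1/2$. Choose a rational $\nu>\lambda$ with $\nu-\theta c_i<\lambda(1-c_i)$ for all $i$. Take a large $m$ for which $m\nu$ and all $my_i$ are integers. Put $D_i=\max(0,m(\nu-y_i))$, and let $s$ be the first index with $D_s=0$.

By (7) and (8), $D_{i+1}\le D(m-mc_i)$ for $1\le i<s$. Let $S_i$ be an $(m-mc_i)$-schedule of size $D_{i+1}$. Let $A_i$ be the increasing word with letters $D_i+1,\dots,D_{i-1}$, so that $|A_i|\le mc_i$. Define
$$T_1=A_1,\qquad T_{i+1}=A_{i+1}S_iT_i.$$

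By induction, the list of $T_i$ is $A_i$ followed by all other letters in increasing order. Indeed, the list of $S_iT_i$ is then
$$1,\dots,D_{i+1},\quad A_i,\quad A_{i+1},\quad D_{i-1}+1,\dots,D_0,$$
and prefixing $A_{i+1}$ gives the claim for $i+1$. In particular, $T_s$ has an increasing list, and it contains all $D_0$ letters. Its tails have defect at most $m$:

- for a tail beginning in $A_1$, remove the letters of $A_1$;
- for a tail beginning in $S_i$, remove the letters of $A_i$ and the at most $m-mc_i$ letters required by the corresponding tail of $S_i$;
- for a tail beginning in $A_{i+1}$, remove the letters of $A_i$ and $A_{i+1}$.

Thus $D(m)\ge\nu m$ for arbitrarily large $m$, contradicting (7). ∎

### 5.3. Completion of the proofs of Theorems 2 and 3

Fix a schedule $i_1\cdots i_g$ given by Lemma 5.1. Let $q=2^p$, and write $\langle a\rangle$ for the $p$-digit binary expansion of $a$. For $x\in\{0,\dots,q-1\}^D$ put
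$$z(x)=\langle x_{i_1}\rangle\cdots\langle x_{i_g}\rangle.$$
These words have length $k=gp$. Since the list of the schedule is increasing, they increase strictly with $x$ in lexicographic order.

Let position $j$ of $z(x)$ lie in the $u$-th expansion. Let $G_j$ consist of $i_u$ and at most $m$ letters whose removal makes the list of $i_{u+1}\cdots i_g$ increasing.

**Lemma 5.2.** *If $x\le x'$ and these vectors agree on $G_j$, then the tail of $z(x)$ from position $j$ is not greater than the corresponding tail of $z(x')$.*

*Proof.* Suppose the tails first differ in an expansion of coordinate $i$. Then $i\notin G_j$. Every smaller index outside $G_j$ precedes $i$ in the list of $i_{u+1}\cdots i_g$, so that coordinate has already been read and found equal. Thus $i$ is the first coordinate at which $x$ and $x'$ differ, and $x_i<x_i'$. ∎

Write the sequence of all $z(x)$ in the first two letters of the alphabet, then again in the next two, and so on. This gives $z_1\prec\dots\prec z_N$ with $N=\lfloor l/2\rfloor q^D$. For $e\ge1$ put
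$$W_e=z_1^ez_2^e\cdots z_N^e.$$
This word is a nondecreasing sequence of *blocks* of length $k$. Colour position $j$ of a block encoding $x$ by the pair $(j,x|_{G_j})$. There are at most $kq^{m+1}$ colours.

Compare two subwords that begin at positions of the same colour. The rest of the current block is no greater for the left subword. This follows from Lemma 5.2, or from the order of the letters if the blocks use different pairs of letters. The subsequent blocks are aligned, and each is again no greater for the left subword. So the left subword never exceeds the right one. Hence $W_e$ is not $n$-divisible if $kq^{m+1}<n$.

Take the largest $p$ satisfying this inequality. Then $k\le C_\varepsilon\log n$ and $q^{m+1}\ge n/(C_\varepsilon\log n)$. Since $D/(m+1)>4-\varepsilon$, we have
$$N\ge4l\,n^{4-\varepsilon}\qquad\text{for } n\ge n_0(\varepsilon).$$

*Periodic fragments.* The word $W_2$ gives $P(k,n,l)\ge N$.

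*Height.* Take $e=n$. If $z_t^nz_{t+1}$ had a period $\pi<n$, it would have period $\pi k$, forcing $z_{t+1}=z_t$. So this subword does not lie in a power of a word shorter than $n$. These subwords are disjoint for odd $t$, whence $H(n,l)\ge\lfloor N/2\rfloor$.

*Words without $d$-th powers.* Take $e=\lfloor d/(2k)\rfloor$, which is at least $3$ for $d\ge n\ge n_0(\varepsilon)$. A subword $v^d$ would contain at least $d|v|/k-2\ge e|v|+1$ whole blocks. Two of them at a distance of $e|v|$ blocks would coincide, whereas equal blocks of $W_e$ are fewer than $e$ blocks apart. Therefore $\Psi(n,d,l)\ge ekN\ge dN/4$.

**Theorems 2 and 3 are proved.** ∎

## 6. Further improvement of the height estimates

For $l\ge2$ we have shown
$$l\,n^{4-o(1)}\le H(n,l)\le Cl\,n^{24}.$$
Theorem 3 shows that counting distinct periods of length $n^{o(1)}$ cannot raise the lower exponent. Its upper bound does not extend to the height, because §4 needs $k=4n$, and the factor $k^{C_\varepsilon}$ is then too large. Whether $H(n,l)=l\,n^{4+o(1)}$ remains open.

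Theorem 2 concerns words and does not exclude a bound $O(ln^2)$ for the height of PI-algebras. It shows that such a bound cannot follow from the absence of $n$-divisibility alone. Similarly, since $\Psi(n,n,l)\ge l\,n^{5-o(1)}$, estimating $\Psi$ cannot recover Domokos's bound on the nilpotency index.
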